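# The E(n)-local stable homotopy category is rigid for n ≥ p − 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ∞-category of $E(n)$-local spectra at a prime $p$ is determined by its triangulated homotopy category whenever $n\ge p-1$. This includes every height at $p=2$ and every height $n\ge2$ at $p=3$. We also prove that the $K(n)$-local category is rigid for all $n$ at $p=2$, and for $n=p-1$ at odd primes. At positive height, rigidity was previously known only for $(p,n)=(2,1)$. The proof shows that one Postnikov window of one mapping spectrum controls the whole enhancement.

## 1. Introduction

A presentable stable ∞-category $\mathcal D$ is *rigid* if every presentable stable ∞-category $\mathcal C$ admitting a triangulated equivalence $h\mathcal D\simeq h\mathcal C$ is equivalent to $\mathcal D$. Fix a prime $p$ and put $q=2p-2$. Write $L_n\mathrm{Sp}$ and $\mathrm{Sp}_{K(n)}$ for the ∞-categories of $E(n)$-local and $K(n)$-local spectra, where $n\ge1$.

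### Previous results

* Schwede proved that the category of spectra is rigid [S1, S2].
* At $p=2$, Roitzheim proved that $L_1\mathrm{Sp}$ is rigid [Ro], and Ishak proved that $\mathrm{Sp}_{K(1)}$ is rigid [I].
* For $2p-2>n^2+n$, the homotopy category of $L_n\mathrm{Sp}$ is equivalent to an algebraic one. This was conjectured by Franke [F] and proved by Patchkoria and Pstrągowski [PP], after [Pa, Ps]. As a result, rigidity fails when $p$ is large compared with $n$.

Balchin, Roitzheim and Williamson [BRW, §1] record $(p,n)=(2,1)$ as the only known rigid case of positive height. Ishak [I] singles out $n=2$ at $p=2$ and $p=3$ as open.

### New results

**Theorem A.** *If $n\ge p-1$, then $L_n\mathrm{Sp}$ is rigid.*

**Theorem B.** *If $p=2$, or if $n=p-1$, then $\mathrm{Sp}_{K(n)}$ is rigid.*

We also prove a criterion valid at all primes and heights.

**Theorem C.** *Let $\mathcal C$ be presentable and stable, and let $\Psi\colon hL_n\mathrm{Sp}\to h\mathcal C$ be a triangulated equivalence. The spectrum*
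$$\tau_{[0,q]}\operatorname{map}_{\mathcal C}(\Psi L_nS,\Psi E(1))$$
*has two nonzero homotopy groups, in degrees $0$ and $q$. If its $k$-invariant is nonzero, then $\mathcal C\simeq L_n\mathrm{Sp}$.*

Theorem C extends to all heights Roitzheim's detection of exotic models of $L_1\mathrm{Sp}$ by $\alpha_1$ [Ro]. The corresponding criterion for spectra is due to Schwede and Shipley [SS]. We do not decide rigidity in the remaining open cases, all of which have $n\le p-2$ in the $E(n)$-local setting.

### Method

One step of our argument at odd primes parallels an idea of Baues and Blanc [BB]. The differential $d_{r+1}$ of a homotopy spectral sequence depends only on the *Postnikov $r$-stem*, which is the system of windows $\tau_{[k,k+r]}$. It can therefore be studied even when the stem is not realized by an untruncated diagram.

In an unknown model $\mathcal C$, we construct a partially coherent action of $C_p$ on the object corresponding to a summand of Morava $E$-theory. The action need not extend to a coherent one, but it has a differential $d_{q+1}$, which we compute on the window $\tau_{[0,q]}$. Comparison with the Hopkins–Miller differential shows that the window cannot split (§5). At $p=2$, an argument of Schwede with the Moore spectrum suffices instead.

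The second ingredient is a recognition theorem for Morava $E$-theory (§3). It says that this one window, together with the action of the Morava stabilizer group on homotopy groups, forces all the remaining structure. We use no computation of $\pi_*L_nS$.

## 2. Background

We use the following known facts. The smash product is written $\otimes$.

**(F1) Brown–Peterson theory** [Ra, Ch. 4]. Put $v_0=p$ and $I_k=(v_0,\dots,v_{k-1})$. In $BP_*BP=BP_*[t_1,t_2,\dots]$ we have $\eta_R(v_1)=v_1+pt_1$, and for $k\ge1$,
$$\eta_R(v_{k+1})\equiv v_{k+1}+v_kt_1^{p^k}-v_k^pt_1\pmod{I_k}.$$
A $BP_*$-module $N$ is *Landweber exact* if each $v_k$ acts injectively on $N/I_kN$. In that case $N\otimes_{BP_*}-$ is exact on comodules. Every finitely presented comodule has a finite filtration whose quotients are shifts of comodules $BP_*/I_j$ [La].

**(F2) Morava $E$-theory** [GH; Ra, Ch. 6; HMS, §2]. Let $E=E_h$ be the Morava $E$-theory of the Honda formal group of height $h\ge1$ over $\mathbb F_{p^h}$. It is a Landweber exact $\mathbb E_\infty$-ring with
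$$E_*=W(\mathbb F_{p^h})[[u_1,\dots,u_{h-1}]][u^{\pm1}],\qquad |u|=2.$$
When $h$ is fixed, $E_t$ denotes $\pi_tE$. Put $\mathfrak m=I_hE_*$ and $K_*=E_*/\mathfrak m$. A homogeneous element outside $\mathfrak m$ is a unit.

The stabilizer group $G=\mathbb D^\times/p^{\mathbb Z}$ acts on $E$. Here $\mathbb D$ is a central division algebra over $\mathbb Q_p$, with maximal order $\mathcal O$ and uniformizer $\Pi$. We need the following properties.

* The pro-$p$ subgroup $G_1=1+\Pi\mathcal O$ acts trivially on $K_*$.
* $K_{2j}^G=0$ unless $p^h-1$ divides $j$.
* For $g\in G_1$, the element $(gv_1-v_1)/p$ is a unit exactly when $g\notin1+\Pi^2\mathcal O$.
* A central element $z\in\mathbb Z_p^\times$ acts on $E_{2j}$ by $z^j$. The opposite convention would make no difference below.
* No element outside $\mathbb Z_p^\times$ centralizes an open subgroup, because open subgroups of $\mathcal O^\times$ span $\mathbb D$.

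**(F3) Operations** [H]. The graded ring $\Lambda=[E,E]_*$ is the completed twisted group ring $E_*[[G]]$. Thus $\Lambda_t=\lim_V E_t[G/V]$, with $V$ running over open normal subgroups, is the compact group of $E_t$-valued measures on $G$. The product and the action on $E_*$ are continuous. The ring $\Lambda$ is even and torsion-free.

**(F4) Localizations** [HS, §§6–8, especially Theorems 6.19, 8.5 and 8.9]. Let $V_j$ be a finite spectrum of type $j$.

* The sphere $L_{K(h)}S$ lies in the thick subcategory $\operatorname{thick}(E)$ generated by $E$.
* The category $\mathrm{Sp}_{K(h)}$ is compactly generated. Its compact objects form $\operatorname{thick}(L_hV_h)$. They are exactly the $K(h)$-local spectra whose $E$-cohomology is finite in each degree.
* The localization $L_n$ is smashing. An $E(n)$-local spectrum $Z$ has a finite filtration with monochromatic layers $M_jZ$, for $0\le j\le n$. The layer $M_jZ$ lies in the localizing subcategory generated by $L_jV_j$, and it vanishes if $K(j)_*Z=0$.

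**(F5) The Hopkins–Miller calculation** [N; HMS, §2]. Let $p$ be odd and $h=p-1$. There is an element $\zeta\in G_1$ of order $p$, and $\zeta\notin1+\Pi^2\mathcal O$. Put $C_p=\langle\zeta\rangle$. In positive cohomological degrees, $H^*(C_p;E_*)$ agrees with
$$\mathbb F_{p^h}[\alpha,\beta,\delta^{\pm1}]/(\alpha^2),\qquad |\alpha|=(1,q),\quad|\beta|=(2,pq),\quad|\delta|=(0,2p).$$
In the homotopy fixed point spectral sequence, $\beta$ is a permanent cycle and $d_{q+1}\delta$ is a nonzero multiple of $\alpha\beta^{p-1}\delta^{1-h^2}$.

## 3. Recognizing Morava E-theory

Fix any $p$ and any $h\ge1$. Choose $v\in\pi_q(S/p)$ with $BP$-Hurewicz image $v_1$. Suppose that $Y$ is a spectrum with even homotopy and a chosen class $1\in\pi_0Y$. Define
$$f(Y)\in\pi_q(S/p\otimes Y)=(\pi_qY)/p$$
to be the image of $v$ under $1\colon S\to Y$. It depends only on $\tau_{[0,q]}Y$ and the class $1$.

An *$E$-pair* $(A,Y)$ consists of an $\mathbb E_1$-ring $A$ and a left $A$-module $Y$, with identifications $\pi_*A=\Lambda$ of rings and $\pi_*Y=E_*$ of $\Lambda$-modules. For such a pair, $f(Y)\in E_q/p$ is $G$-invariant. Choose a lift $\tilde f\in E_q$ and set
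$$\chi_Y(g)=(g\tilde f-\tilde f)/p\ \bmod\mathfrak m,\qquad g\in G_1.$$
This does not depend on the lift, since $G_1$ acts trivially on $K_*$. Call the pair *nondegenerate* if $\chi_Y\ne0$.

If $f(Y)=cv_1$ with $c\in\mathbb F_p$, then by (F2) the pair is nondegenerate exactly when $c\ne0$. In particular, the standard pair $(\operatorname{end}(E),E)$ is nondegenerate.

**Theorem 3.1.** *If $(A,Y)$ is a nondegenerate $E$-pair, then $Y\simeq E$ and the action map $\pi_*A\to[Y,Y]_*$ is bijective.*

The proof occupies the rest of this section.

### 3.1. Cofree comodules

Write the coaction on a $BP_*BP$-comodule $N$ as
$$\rho(x)=\sum_{\mathbf i}r_{\mathbf i}(x)\,t^{\mathbf i},\qquad\text{so that }\rho(ax)=\eta_R(a)\rho(x)\text{ for }a\in BP_*.$$
Let $|\mathbf i|$ be the degree of the monomial $t^{\mathbf i}$. Call $N$ *cofree* if it has an exhaustive increasing filtration by graded subgroups $F_d$, zero for $d<0$, such that $r_{\mathbf i}F_d\subset F_{d-|\mathbf i|}$ and each map
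$$(r_{\mathbf i})_{|\mathbf i|=d}\colon F_d/F_{d-1}\longrightarrow\bigoplus_{|\mathbf i|=d}F_0$$
is bijective. These conditions force $F_d=\{x: r_{\mathbf i}x=0\text{ for }|\mathbf i|>d\}$. Hence the filtration is unique, comodule maps preserve it, and $F_0$ is the group of primitives.

**Lemma 3.2.**

(a) *If $Y$ is $p$-local with even homotopy, then $BP_*Y$ is cofree. Its filtration is $F_d=\pi_*(BP^{(d)}\otimes Y)$, where $BP^{(d)}$ is the $d$-skeleton of the minimal cell structure. In particular, $F_0=\pi_*Y$.*

(b) *A map of cofree comodules that is injective (respectively bijective) on $F_0$ is injective (respectively bijective). In the injective case its cokernel is cofree, and the primitives of the cokernel are the cokernel of the map on primitives.*

*Proof.* (a) The cells of $BP$ are even, so the skeletal long exact sequences break into short ones. Thus $F_d/F_{d-1}=H_d(BP)\otimes\pi_*Y$. The $r_{\mathbf i}$ are induced by Quillen's operations $BP\to\Sigma^{|\mathbf i|}BP$, which we may take to be cellular. Those with $|\mathbf i|=d$ induce the functionals on $H_d(BP)$ dual to its basis $\{t^{\mathbf i}\}$.

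(b) On each filtration quotient, the map is a direct sum of copies of the map on $F_0$. This proves the first claim. If these maps are injective, the image filtration on the cokernel has their cokernels as its quotients. This proves the second claim. ∎

### 3.2. A derivation of Λ

Let $(A,Y)$ be an $E$-pair and put $N=BP_*Y$. This is a module over the ring $BP_*A$, in which the image of $BP_*$ is central. The coaction $\rho$ respects products. By Lemma 3.2, the primitives of $BP_*A$ form the subring $\Lambda$, and there is $\xi\in BP_qA$ with
$$\rho(\xi)=\xi+t_1.$$
The elements $a=v_1-p\xi$ and $D(\lambda)=\lambda\xi-\xi\lambda$, for $\lambda\in\Lambda$, are primitive. So $a\in\Lambda_q$, and $D$ is a derivation of $\Lambda$ satisfying
$$pD(\lambda)=a\lambda-\lambda a.\tag{1}$$
The element $f_1=a\cdot1\in E_q$ equals $v_1\cdot1$ in $N/p$, so it lifts $f(Y)$. Since $g\cdot1=1$ for $g\in G$, equation (1) gives
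$$gf_1-f_1=-p\,D(g)\cdot1.\tag{2}$$
Nondegeneracy therefore says that $D(g)\cdot1$ is a unit for some $g\in G_1$.

Left and right multiplication by $\xi$ commute with each other, so
$$\lambda\xi^{p^k}-\xi^{p^k}\lambda\equiv D^{p^k}(\lambda)\pmod p.\tag{3}$$
We now control the iterates of $D$. Put $G_c=1+p\mathbb Z_p$, a central subgroup of $G$. The next lemma uses the orbit count familiar from centres of Iwasawa algebras [Ar].

**Lemma 3.3.** *A homogeneous central element $\mu$ of $\Lambda/p$ is a measure supported on $G_c$, and its values are $G$-invariant.*

*Proof.* Let $t$ be the degree of $\mu$. Commuting with $G$ means that $\mu(gWg^{-1})=g\mu(W)$ for every clopen set $W\subset G$.

Let $W$ be a coset of an open normal subgroup $V$, disjoint from $\mathbb Z_p^\times$. Fix $r$, and choose an open pro-$p$ subgroup $H\subset V$ acting trivially on the finite group $(E_*/\mathfrak m^r)_t$. The group $H$ acts on $W$ by conjugation, without fixed points by (F2). By compactness, there is an open normal subgroup $V'\subset V$ of $G$ such that $H$ has no fixed points on $W/V'$.

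Every $H$-orbit in $W/V'$ has size divisible by $p$, and $\mu$ is constant on each orbit modulo $\mathfrak m^r$. So $\mu(W)\equiv0$ modulo $\mathfrak m^r$ for every $r$, and $\mu(W)=0$.

Thus $\mu$ is supported on the central subgroup $\mathbb Z_p^\times$, and its values are consequently invariant. Finally, $\mu u=u\mu$ says that the function $z\mapsto z-1\bmod p$ annihilates $\mu$. So the support lies in $G_c$. ∎

**Lemma 3.4.** *If $h\ge2$, we can choose $\xi$ so that, for all $g\in G$ and $r\ge1$,*
$$D^r(g)\cdot1\equiv(D(g)\cdot1)^r\pmod{\mathfrak m}.$$

*Proof.* Let $\Lambda_c=E_*[[G_c]]\subset\Lambda$, and let $\mathfrak n\subset\Lambda_c$ be the two-sided ideal of measures with values in $\mathfrak m$.

By (1), $a$ is central modulo $p$. Adding an element of $\Lambda_q$ to $\xi$ changes $a$ by an arbitrary element of $p\Lambda_q$. By Lemma 3.3 we may therefore arrange that $a\in\Lambda_c$. The values of $a$ are invariant modulo $p$, and $K_q^G=0$ because $h\ge2$. Hence $a\in\mathfrak n$.

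For $f\in E_{2i}$, $f'\in E_{2j}$ and $z,z'\in G_c$, we have
$$(f[z])(f'[z'])-(f'[z'])(f[z])=(z^j-z'^{\,i})\,ff'\,[zz'],$$
where brackets denote group elements. The scalar $z^j-z'^{\,i}$ is divisible by $p$. By continuity, commutators of $\mathfrak n$ with $\Lambda_c$ lie in $p\mathfrak n$. Equation (1) now gives $D(\Lambda_c)\subset\mathfrak n$.

Also $D(g)=\sigma g$, where $\sigma=(a-gag^{-1})/p\in\Lambda_c$. By induction, $D^r(g)=\sigma_rg$ with $\sigma_r\in\Lambda_c$ and
$$\sigma_{r+1}=D(\sigma_r)+\sigma_r\sigma.$$
Hence $\sigma_r\equiv\sigma^r$ modulo $\mathfrak n$. The map $\Lambda_c\to K_*$ sending $\lambda$ to $\lambda\cdot1$ is a ring homomorphism that kills $\mathfrak n$. Applying it proves the lemma. ∎

### 3.3. Landweber exactness

From now on, assume that the pair is nondegenerate. Choose $\xi$ as in Lemma 3.4 if $h\ge2$. Fix $g\in G_1$ such that $D(g)\cdot1$ is a unit.

**Proposition 3.5.** *There are elements $f_0=p,f_1,\dots,f_h\in E_*$ with $|f_k|=|v_k|$ such that, writing $J_k=(f_0,\dots,f_{k-1})$, the following hold for $0\le k\le h$.*

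1. *The comodule $N/I_kN$ is cofree, and its primitives are the quotient $E_*/J_k$ of $F_0N=E_*$.*
2. *In $N/I_kN$ we have $v_k\cdot1=f_k$.*
3. *We have $f_k\notin J_k+\mathfrak m^2$.*

*Moreover, $J_h=\mathfrak m$ and $N$ is Landweber exact.*

*Proof.* The case $k=0$ is Lemma 3.2(a). Suppose that the three statements hold up to some $k<h$.

By statement 2, each $f_j$ with $j\le k$ is $G$-invariant modulo $J_j$. Since $K^G_{|v_j|}=0$ for $0<j<h$, induction on $j$ shows that $f_0,\dots,f_k\in\mathfrak m$. By statement 3, these elements are linearly independent in $\mathfrak m/\mathfrak m^2$. They therefore form a regular sequence.

Multiplication by $v_k$ on $N/I_kN$ is a $\Lambda$-linear comodule map. On the primitives $E_*/J_k$ it is multiplication by $f_k$, which is injective. By Lemma 3.2(b), $v_k$ acts injectively on $N/I_kN$, and statement 1 holds for $k+1$.

Next we construct $f_{k+1}$ satisfying statement 2 and
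$$gf_{k+1}-f_{k+1}\equiv(\text{unit})\cdot f_k\pmod{J_k}.\tag{4}$$
For $k=0$, this is (2). For $k\ge1$, put
$$y=(\xi^{p^k}-v_k^{p-1}\xi)\cdot1\in N/I_kN.$$
Then $\rho(y)=y+(t_1^{p^k}-v_k^{p-1}t_1)\cdot1$. By (F1), the element $v_{k+1}\cdot1-v_ky$ is primitive. Let $f_{k+1}\in E_*$ represent it. Statement 2 holds for $k+1$, and (3) gives
$$gf_{k+1}-f_{k+1}\equiv-f_k\bigl(D^{p^k}(g)\cdot1-f_k^{p-1}D(g)\cdot1\bigr)\pmod{J_k}.$$
The expression in parentheses is a unit, by Lemma 3.4 and because $f_k\in\mathfrak m$. This proves (4).

Suppose that statement 3 failed for $k+1$. Then $f_{k+1}\equiv wf_k$ modulo the invariant ideal $J_k+\mathfrak m^2$, for some $w\in E_*$. Since $gw-w\in\mathfrak m$, we would have
$$gf_{k+1}-f_{k+1}\equiv(gw-w)f_k\equiv0\pmod{J_k+\mathfrak m^2}.$$
Together with (4), this contradicts statement 3 for $k$. The induction is complete.

The $h$ elements $f_0,\dots,f_{h-1}$ form a basis of $\mathfrak m/\mathfrak m^2$, so $J_h=\mathfrak m$. By statement 3, $f_h$ is a unit. Lemma 3.2(b) then shows that $v_h$ acts bijectively on $N/I_hN$. Hence $N/I_kN=0$ for $k>h$, and $N$ is Landweber exact. ∎

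The proposition also applies to the standard pair, and so to $N'=BP_*E$.

### 3.4. The equivalence Y ≃ E

Since $E$ is Landweber exact, the sequence $v_0,\dots,v_{h-1}$ is regular on $E_*Y=E_*\otimes_{BP_*}N$. Lift a $K_*$-basis of $E_*Y/\mathfrak m$ to a map $P\to E\otimes Y$ from a free $E$-module. This map becomes an equivalence after coning off $v_0,\dots,v_{h-1}$. Since $E$ is $\mathfrak m$-complete, restriction gives
$$[Y,E]_*\cong\operatorname{Hom}_{E_*}(\pi_*P,E_*).$$
This has two consequences.

**(i)** Every $BP_*$-linear map $N/I_hN\to K_*$ is induced by some $\varphi\colon Y\to E$, as the composite $N\to BP_*E\to E_*\to K_*$.

**(ii)** A map $Y\to E$ of any degree is determined by its effect on homotopy groups. Indeed, it is determined by the associated $E_*$-linear map $E_*Y\to E_*$. The target is torsion-free, and $E_*Y\otimes\mathbb Q$ is generated over $E_*\otimes\mathbb Q$ by $\pi_*Y$. Applied to the standard pair, this shows that $\Lambda$ acts faithfully on $E_*$.

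Both $F_0(N/I_hN)=E_*/\mathfrak m$ and $K_*$ are modules over the graded field $\mathbb F_p[v_h^{\pm1}]$, and they have the same finite order in each degree. So there is an isomorphism between them. To apply (i), we need a $BP_*$-linear map $N/I_hN\to K_*$ extending it. This requires care, because the $v_j$ with $j>h$ act as zero on $K_*$ for the standard orientation of $E$.

Put $\bar N=N/(I_h,v_{h+1},v_{h+2},\dots)N$. We claim that $F_0(N/I_hN)\to\bar N$ is injective. A nonzero homogeneous primitive $x\in N/I_hN$ defines a comodule map
$$\Sigma^{|x|}BP_*/I_h\longrightarrow N/I_hN.$$
This map is injective. Otherwise its kernel would be a nonzero invariant ideal of $BP_*/I_h$, and so would contain a power of $v_h$ [Ra, Theorem 4.3.2], whereas $v_h$ acts bijectively on the target. Tensoring with the Landweber exact module $E(h)_*$ preserves this injection and turns the target into $\bar N$. So $x$ has nonzero image in $\bar N$, proving the claim.

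We can therefore extend our isomorphism to an $\mathbb F_p[v_h^{\pm1}]$-linear map $\bar N\to K_*$. The composite $N/I_hN\to\bar N\to K_*$ is $BP_*$-linear, and by (i) it is induced by some $\varphi\colon Y\to E$.

The multiplication map identifies $F_0(N'/I_hN')$ with $K_*$. So $\varphi_*\colon N/I_hN\to N'/I_hN'$ is bijective on primitives, and hence bijective by Lemma 3.2(b).

It remains to pass to homotopy groups. Choose a decreasing sequence of ideals
$$I(r)=(v_0^{rb_0},\dots,v_{h-1}^{rb_{h-1}}),\qquad r\ge1.$$
Here $b_k=b_k(r)$ is a power of $p$ so large that $v_k^{b_k}$ is invariant modulo the preceding generators. Such a power exists because $I_k$ is nilpotent modulo those generators.

The comodule $BP_*/I(r)$ has a finite filtration by shifts of $BP_*/I_j$ with $j\ge h$. Both $N$ and $N'$ are Landweber exact. The five lemma therefore shows that $\varphi_*\colon N/I(r)N\to N'/I(r)N'$ is bijective.

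The generators of $I(r)$ form a regular sequence on $N$. Applying Lemma 3.2(b) once for each generator gives
$$F_0(N/I(r)N)=E_*/(e_0^r,\dots,e_{h-1}^r).$$
Here $e_k\in E_*$ represents the primitive $v_k^{b_k}\cdot1$ at the $k$-th stage, so $e_k\equiv f_k^{b_k}$ modulo $J_k$. The ideal $(e_0^r,\dots,e_{h-1}^r)$ therefore has radical $\mathfrak m$ and is contained in $\mathfrak m^r$. Since $E_*$ is complete,
$$\pi_*Y\cong\lim_rF_0(N/I(r)N).$$
The same holds for $E$ and $N'$. Thus $\varphi$ is an equivalence.

### 3.5. The operations

Let $\theta=\pi_*\varphi$, an additive automorphism of $E_*$. Define
$$\Phi\colon\Lambda=\pi_*A\longrightarrow[Y,Y]_*\cong[E,E]_*=\Lambda$$
using conjugation by $\varphi$. The element $\Phi(\lambda)$ acts on $E_*$ as $\theta\lambda\theta^{-1}$. Since the action is faithful, $\Phi$ is injective. We prove surjectivity by counting.

If $M\subset E_*$ is a graded $\Lambda$-submodule, then so is $\theta^{-1}M$, and the two have the same index in degree $0$. There are only finitely many such submodules of index at most $r$, because each is an ideal containing $\mathfrak m^r$. Hence $\theta^{-1}$ permutes them, and their intersection $M(r)$ satisfies $\theta M(r)=M(r)$. Also $\bigcap_rM(r)=0$, because every power of $\mathfrak m$ is a submodule of finite index.

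Fix a degree $t$, and consider the finite group
$$Q_r=\prod_{|j|\le r}\operatorname{Hom}\bigl((E_*/M(r))_j,\,(E_*/M(r))_{j+t}\bigr).$$
Conjugation by $\theta$ is a permutation of $Q_r$. It maps the image of $\Lambda_t$ into itself, and hence onto itself.

Given $\mu\in\Lambda_t$, the set of $\lambda\in\Lambda_t$ with the same image in $Q_r$ as $\theta^{-1}\mu\theta$ is therefore nonempty. These sets are closed and decrease with $r$. By compactness, some $\lambda$ belongs to all of them. Then $\Phi(\lambda)$ and $\mu$ act identically on $E_*$, so they are equal. This proves Theorem 3.1. ∎

## 4. From recognition to rigidity

Let $\mathcal T$ be either $hL_n\mathrm{Sp}$ or $h\mathrm{Sp}_{K(n)}$, and let $\mathbb S\in\mathcal T$ be the local sphere. The *relevant heights* are $1\le h\le n$ in the first case and $h=n$ in the second. Let $\Psi\colon\mathcal T\to h\mathcal C$ be a triangulated equivalence, with $\mathcal C$ presentable and stable. Put
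$$X=\Psi\mathbb S,\qquad U(Z)=\operatorname{map}_{\mathcal C}(X,\Psi Z).$$
Then $U\colon\mathcal T\to h\mathrm{Sp}$ is exact, and $\pi_*UZ\cong\pi_*Z$ naturally. At each relevant height, $(\operatorname{end}_{\mathcal C}(\Psi E),UE)$ is an $E$-pair.

**Proposition 4.1.** *If these pairs are nondegenerate at all relevant heights, then $\mathcal C$ is equivalent to $L_n\mathrm{Sp}$, respectively $\mathrm{Sp}_{K(n)}$.*

*Proof.* Fix a relevant height $h$. By Theorem 3.1, $UE\simeq E$ and $U$ is bijective on the graded endomorphisms of $E$. Hence $U$ restricts to an autoequivalence of $\operatorname{thick}(E)$. It preserves and reflects degreewise finiteness of $E$-cohomology. By (F4), it therefore restricts to an autoequivalence of $\operatorname{thick}(L_hV_h)$.

Consider first the $K(n)$-local case. The exact functor $\operatorname{map}_{\mathcal C}(X,-)$ takes the compact objects of $\mathcal C$ to those of $\mathrm{Sp}_{K(n)}$. It is an equivalence on the homotopy categories of compact objects, hence an equivalence of these stable ∞-categories. Both $\mathcal C$ and $\mathrm{Sp}_{K(n)}$ are compactly generated, since this can be checked in the homotopy category [Lu, §1.4.4]. Taking Ind-completions finishes this case.

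Now consider the $E(n)$-local case. Put $S_h=L_{K(h)}S$, which lies in $\operatorname{thick}(E)$. The class $1\in\pi_0US_h$ induces a bijection
$$[US_h,UZ]\cong[S_h,Z]\cong\pi_0UZ\qquad\text{for all }Z\in\operatorname{thick}(E).$$
By the Yoneda lemma, $1\colon S\to US_h$ extends to an equivalence $S_h\simeq US_h$. The same conclusions hold for $h=0$, because $S_0=H\mathbb Q$ is determined by its homotopy groups.

The functor $U$ preserves coproducts, because $\pi_*U=\pi_*$ and $L_n$ is smashing. Therefore $U(M_jZ)$ lies in the localizing subcategory generated by $L_jV_j$. All objects of that subcategory are $E(n)$-local, and they are $K(h)$-acyclic for $h\ne j$. By (F4), $UZ$ is always $E(n)$-local, and it is $K(h)$-acyclic whenever $Z$ is.

Put $R=U\mathbb S=\operatorname{end}_{\mathcal C}(X)$. For each $0\le h\le n$, we have shown that $R\to US_h$ and the composite $S\to R\to US_h$ are $K(h)$-equivalences. So the unit $S\to R$ is an $E(n)$-localization, and $R\simeq L_nS$ as $\mathbb E_1$-rings. Since $X$ is a compact generator, the Schwede–Shipley theorem [Lu, 7.1.2.1] gives $\mathcal C\simeq\mathrm{Mod}_R\simeq L_n\mathrm{Sp}$. ∎

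We next express all the classes $f(UE)$ in terms of a single element. Choose an isomorphism $\Psi(\mathbb S/p)\cong S/p\otimes X$ compatible with the two distinguished triangles on $p\colon X\to X$. Let $x\in\pi_q(\mathbb S/p)$ correspond to $v\otimes X$.

**Lemma 4.2.** *If $Z\in\mathcal T$ is a ring spectrum with even torsion-free homotopy, then $f(UZ)$ is the image of $x$ under the unit map $\mathbb S/p\to Z/p$.*

*Proof.* Identify $\Psi(Z/p)$ with $S/p\otimes\Psi Z$ in the same way. The map $S/p\otimes X\to S/p\otimes\Psi Z$ corresponds to an extension of $\mathbb S\to Z\to Z/p$ over $\mathbb S/p$. There is only one such extension, because $\pi_1(Z/p)=0$. ∎

**Lemma 4.3.** *In the $E(n)$-local case, define $c\in\mathbb F_p$ by $f(UE(1))=cv_1$. Then $f(UE)=cv_1$ at every relevant height. In particular, the pairs are nondegenerate at all heights if $c\ne0$, and at none if $c=0$.*

*Proof.* The ring $\pi_*(E(1)\otimes E)/p$ is nonzero, and by Landweber exactness it is flat over the domain $E_*/p$. So $E_*/p$ injects into it. In this ring the images of $x$ coming from $E(1)$ and from $E$ agree, as do the two images of $v_1$. Now apply Lemma 4.2. ∎

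**Proof of Theorem C.** The $k$-invariant of $\tau_{[0,q]}UE(1)$ lies in $H^{q+1}(H\mathbb Z_{(p)};\mathbb Z_{(p)})\cong\mathbb Z/p$. All nonzero $k$-invariants give equivalent spectra, namely $\tau_{\le q}BP$. Since $f(BP)=v_1\ne0$, the hypothesis gives $c\ne0$. Apply Lemma 4.3 and Proposition 4.1. ∎

At $p=2$, nondegeneracy follows from the relation on the Moore spectrum used by Schwede [S1].

**Proposition 4.4.** *If $p=2$, then $f(UE)=v_1$ at every relevant height.*

*Proof.* Write $i\colon\mathbb S\to\mathbb S/2$ and $\partial\colon\mathbb S/2\to\Sigma\mathbb S$ for the maps in the distinguished triangle. The class $\eta'=\partial x$ corresponds to $\eta\otimes X$.

The relation $2\cdot\mathrm{id}=i\eta\partial$ holds on the Moore spectrum. Tensoring it with $\mathbb S$ and with $X$ gives
$$i\eta\partial=2\cdot\mathrm{id}_{\mathbb S/2}=i\eta'\partial.$$
Hence $i(\eta'-\eta)=2z$ for some $z\in\pi_1(\mathbb S/2)$. Now $2z=i\eta w$, where $w=\partial z\in\pi_0\mathbb S$ is killed by $2$. Thus $\eta'=\eta+\eta w+2y$ for some $y\in\pi_1\mathbb S$, and necessarily $4y=0$.

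It follows that $x-v-vw$ has boundary $2y$, so it is the reduction of a class in $\pi_2(\mathbb S/4)$. The image of that class in $E_2/4$ is fixed by $-1\in G$, which acts by the scalar $-1$. The image is therefore divisible by $2$. Also $w$ maps to zero in the torsion-free group $E_0$. So $x$ and $v$ have the same image in $E_2/2$. ∎

## 5. Odd primes

**Proposition 5.1.** *Let $p$ be odd, and suppose that $h=p-1$ is a relevant height. Then the pair $(\operatorname{end}_{\mathcal C}(\Psi E),UE)$ is nondegenerate.*

*Proof.* Put $Y=UE$ and let $\zeta$ be as in (F5). Suppose, for a contradiction, that $\chi_Y(\zeta)=0$.

Let $b\in H^2(C_p;\mathbb Z)$ be the standard periodicity class. We need three consequences of (F5).

**(a)** $H^s(C_p;E_t)=0$ if $s>0$ is even and $2p\nmid t$.

**(b)** The reduction map $H^1(C_p;E_q)\to H^1(C_p;K_q)$ is injective. Its source is one-dimensional over $\mathbb F_{p^h}$, and the cocycle $g\mapsto(gv_1-v_1)/p$ has nonzero reduction by (F2).

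**(c)** There is a nonzero $\kappa\in H^{q+1}(C_p;K_q)$ such that, in the homotopy fixed point spectral sequence,
$$d_{q+1}(b^j)\equiv j\,b^j\kappa\pmod{\mathfrak m}.\tag{5}$$
Indeed, the image of $b$ in $H^2(C_p;E_0)$ is nonzero modulo $\mathfrak m$, so it is a nonzero multiple of $\beta\delta^{-h}$. Hence $d_{q+1}b$ is a nonzero multiple of $\alpha b^p$. Now use (b) and the Leibniz rule.

**Step 1: a partially coherent action in $\mathcal C$.** Let $e\in\Lambda_0$ be the averaging idempotent of the central subgroup $\mu_{p-1}\subset\mathbb Z_p^\times$. It splits off the summand $L=E^{h\mu_{p-1}}$ of $E$. The groups $\pi_tL$ and $[L,L]_t=e\Lambda_te$ vanish unless $q\mid t$. When $q\mid t$, we have $\pi_tL=E_t$, and $[L,L]_t$ is a summand of the $C_p$-bimodule $\Lambda_t$.

Give $BC_p$ its standard cell structure, with one cell in each dimension. Let $B$ be its $(3q+1)$-skeleton. We claim that the action of $C_p$ on $\Psi L$ in $h\mathcal C$ lifts to a local system
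$$\mathcal L\colon B\longrightarrow B\mathrm{Aut}_{\mathcal C}(\Psi L).$$
The obstructions lie in $H^{t+2}(C_p;[L,L]_t)$ for $0<t\le3q-1$, with $C_p$ acting by conjugation. Only $t=q$ and $t=2q$ can contribute, and neither is divisible by $2p$.

Under conjugation, each $E_t[G/V]$ is a direct sum of copies of $E_t$ and of induced modules. So $H^{t+2}(C_p;E_t[G/V])=0$ by (a). Inverse limits of compact abelian groups are exact, so $H^{t+2}(C_p;\Lambda_t)=0$. This proves the claim.

**Step 2: two towers.** Filter $\lim_B\mathcal L$ by the fibres of the restriction maps to the skeleta of $B$. Transport this finite tower along $\Psi^{-1}$, and choose representatives of its maps. We obtain a filtered spectrum $T'$. Its spectral sequence is the twisted Atiyah–Hirzebruch spectral sequence of the local system
$$\mathcal Y=\operatorname{map}_{\mathcal C}(X,\mathcal L).$$
The usual coherent $C_p$-action on the spectrum $L$ gives a second filtered spectrum $T$ by the same construction.

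Both towers have layers $\Sigma^{-s}L$ for $0\le s\le3q+1$. We identify the layers so that both $E_1$-terms are the cellular cochain complex of $B$. The connecting maps between layers are then
$$\partial_s=\begin{cases}\zeta-1,&s\text{ even},\\ \nu=1+\zeta+\dots+\zeta^{p-1},&s\text{ odd}.\end{cases}$$
By sparseness, both spectral sequences have $(q+1)$-st page $H^*(B;\pi_*L)$. Write $d$ for the differential $d_{q+1}$ of $T$, and $d'$ for that of $T'$. By naturality, $d$ satisfies (5).

**Step 3: computing $d'$ on a window.** We show that
$$d'(b^j)=b^jd'(1).\tag{6}$$
By naturality for the maps $\mathcal Y\leftarrow\tau_{\ge0}\mathcal Y\to\tau_{[0,q]}\mathcal Y$, the differential
$$d'\colon H^s(B;\pi_0\mathcal Y)\to H^{s+q+1}(B;\pi_q\mathcal Y)$$
can be computed on the window $\tau_{[0,q]}\mathcal Y$. This parallels the principle of [BB].

Let $C\alpha_1=BP^{(q)}$, and let $i\colon\mathcal Y\to C\alpha_1\otimes\mathcal Y$ be induced by the bottom cell. On $\pi_q$ we get an extension of $E_0$-modules with semilinear $C_p$-action,
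$$0\to E_q\xrightarrow{\,i_*\,}\pi_q(C\alpha_1\otimes Y)\to E_0\to0.$$
By Lemma 3.2(a), the element $\xi\cdot1$ is a lift of $1\in E_0$. The associated cocycle is $g\mapsto D(g)\cdot1$. By (2), its value at $\zeta$ reduces to $-\chi_Y(\zeta)=0$. By (b), the cocycle is a coboundary. Thus $1$ has an invariant lift, and the extension splits equivariantly. In particular, $i_*$ is injective on $H^*(B;\pi_q\mathcal Y)$.

The spectrum $\tau_{\le q}C\alpha_1\simeq\tau_{\le q}BP$ has even homotopy, so its Atiyah–Hirzebruch spectral sequence for $\mathbb{CP}^\infty$ collapses. Since $b^j$ is pulled back from $\mathbb{CP}^\infty$, it is a permanent cycle in the corresponding spectral sequence for $B$. There is a natural pairing of windows
$$\tau_{\le q}C\alpha_1\otimes\tau_{[0,q]}\mathcal Y\longrightarrow\tau_{[0,q]}(C\alpha_1\otimes\mathcal Y).$$
All three have homotopy only in degrees $0$ and $q$. The Leibniz rule gives $i_*d'(b^j)=i_*(b^jd'(1))$, and (6) follows.

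Reduce modulo $\mathfrak m$. Since $C_p$ acts trivially on $K_q$, we have $H^s(B;K_q)=K_q$ for $0\le s\le3q+1$. In this range, multiplication by $b$ is the identity up to sign. Let $\omega$ be the reduction of $d'(1)$. By (5) and (6),
$$(d'-d)(b^j)\equiv b^j(\omega-j\kappa)\pmod{\mathfrak m},\qquad0\le j\le q.\tag{7}$$

**Step 4: comparing the towers.** Let $\mathcal H$ be the internal hom from $T$ to $T'$ in filtered spectra. Its associated graded is
$$\operatorname{gr}^r\mathcal H\simeq\prod_s\operatorname{map}(\operatorname{gr}^sT,\operatorname{gr}^{s+r}T');$$
see [GP]. Its spectral sequence has first page $\prod_s[L,L]_t$ in bidegree $(r,t)$, and $d_1$ is the graded commutator with the maps $\partial_s$.

The identity maps of the layers define a $d_1$-cycle $\iota$ of bidegree $(0,0)$. By sparseness it survives to the $(q+1)$-st page. Represent $d_{q+1}\iota$ by a $d_1$-cycle $(\gamma_s)_{0\le s\le2q}$, where $\gamma_s\in[L,L]_q\subset\Lambda_q$. For even $s\le2q-2$, the cycle condition reads
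$$\nu\gamma_s=\pm\gamma_{s+1}(\zeta-1),\qquad(\zeta-1)\gamma_{s+1}=\pm\gamma_{s+2}\,\nu,\tag{8}$$
with signs depending only on $s$. The Leibniz rule for the evaluation pairing $\mathcal H\otimes T\to T'$ shows that
$$(d'-d)(b^j)\text{ is represented by }\pm\gamma_{2j}\cdot1\in E_q.\tag{9}$$

**Step 5: periodicity.** We claim that
$$\gamma_0\cdot1\equiv\pm\gamma_q\cdot1\equiv\pm\gamma_{2q}\cdot1\pmod{\mathfrak m}.\tag{10}$$
Choose an open normal subgroup $V\subset G$ with $\zeta\notin V$. Project (8) to the $C_p$-bimodule $K_q[G/V]$. The reduction of $\gamma_s\cdot1$ is the sum $\varepsilon(\gamma_s)$ of the coefficients of $\gamma_s$.

This bimodule is a direct sum over the $C_p\times C_p$-orbits in $G/V$. Each orbit has size $p^2$ or $p$, and we treat the orbits separately. Write $x$ and $y$ for left and right multiplication by $\zeta-1$. Left and right multiplication by $\nu$ are then $x^{p-1}$ and $y^{p-1}$.

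*An orbit of size $p^2$* contributes $K_q[x,y]/(x^p,y^p)$, with $\varepsilon$ the constant term. Setting $y=0$ in the first equation of (8) gives $\varepsilon(\gamma_s)=0$. Setting $x=0$ in the second gives $\varepsilon(\gamma_{s+2})=0$.

*An orbit of size $p$* contributes $K_q[x]/(x^p)$, where $y=(1+x)^k-1$ for some $k$ prime to $p$. Write $y=wx$, with $w$ a unit of constant term $k$. Then $y^{p-1}=x^{p-1}$, and (8) gives
$$\varepsilon(\gamma_s)\,x^{p-1}=\pm wx\gamma_{s+1}=\pm k\,\varepsilon(\gamma_{s+2})\,x^{p-1}.$$
Iterating $p-1$ times and using $k^{p-1}=1$ in $\mathbb F_p$, we get $\varepsilon(\gamma_s)=\pm\varepsilon(\gamma_{s+q})$ for $s=0$ and $s=q$. The sign does not depend on the orbit.

Summing over all orbits proves (10).

**Step 6: the contradiction.** Apply (7), (9) and (10) with $j=0$, $j=p-1$ and $j=2p-2$. They show that the three elements
$$\omega,\qquad\omega+\kappa,\qquad\omega+2\kappa$$
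all lie in $\{\omega,-\omega\}$. But they are distinct, because $p$ is odd and $\kappa\ne0$. Hence $\chi_Y(\zeta)\ne0$. ∎

## 6. Proofs of Theorems A and B

Let $\Psi\colon\mathcal T\to h\mathcal C$ be a triangulated equivalence as in §4.

If $p=2$, Proposition 4.4 gives nondegeneracy at every relevant height, in both the $E(n)$-local and the $K(n)$-local case.

If $p$ is odd, the hypotheses of either theorem make $p-1$ a relevant height, and Proposition 5.1 gives nondegeneracy there. In Theorem B this is the only relevant height. In Theorem A, Lemma 4.3 gives nondegeneracy at all the others.

In every case, Proposition 4.1 completes the proof. ∎
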